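\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Tr}{\mathbf{t}}
\newcommand{\Fa}{\mathbf{f}}
\newcommand{\Un}{\mathbf{u}}
\newcommand{\n}{\mathbf{not}}
\newcommand{\DER}[1]{\mathcal{D}_{#1}}
\newcommand{\nil}{\mathit{nil}}
\newcommand{\dep}{\mathit{depth}}
\newcommand{\Cert}{\mathit{Cert}}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\begin{document}

\title{Fixpoint 3-valued semantics and the cost of nested definitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On modal translations of logic programs, the least 3-valued fixpoint of
autoepistemic logic yields the well-founded semantics. It thus expresses a
two-level fixpoint construction by a single fixpoint. We determine the cost
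of doing the same for least and greatest fixpoints nested to any depth. For
nested definitions with $n$ atoms, the smallest equivalent logic program has
worst-case size $n^{\Theta(\log n/\log\log n)}$. Equivalently, this is the
monotone circuit complexity of parity games. The lower bound uses no
complexity assumption and allows arbitrary auxiliary atoms. The upper bound
improves on the size $n^{O(\log n)}$ obtained from universal trees.
\end{abstract}

\section{Introduction}

We study how much can be expressed, at a reasonable size, by one constructive
3-valued fixpoint. We show that nested fixpoints cannot be reduced to a single
tractable one with polynomial overhead, and we find the true overhead up to a
constant factor in the exponent.

Denecker, Marek and Truszczy\'nski \cite{dmt98} approximated skeptical
autoepistemic reasoning by the least fixpoint of a derivation operator. For
general theories, each step of the construction calls a satisfiability solver.
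For translations of logic programs the whole construction takes polynomial
time and gives, depending on the translation, the well-founded semantics
\cite{vg93} or Fitting's semantics \cite{fi85}. This work grew into
approximation fixpoint theory \cite{dmt00}, and into an account of inductive
definitions based on the well-founded semantics.

That account was later extended by inductive and coinductive definitions
nested in one another \cite{hdd10}, and by nested justification systems
\cite{dbs15,mhbd22}. Each level of a nested definition is, by itself, a simple
logic program. It is natural to ask whether the levels can be merged into one
program of polynomial size. We call a program that does the work of all the
levels a {\em flattening}. It may use any auxiliary atoms, but it must givethe right answer also when some parameters of the definition are unknown. This
is needed if it is to replace the definition inside a larger theory, or to
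prune a search in which only some choices have been made.

\begin{theorem}\label{main}
Every nested definition with $n$ atoms has a flattening of size
$n^{O(\log n/\log\log n)}$. For all sufficiently large $n$ there is a nested
definition with at most $n$ atoms all of whose flattenings have size
$n^{\Omega(\log n/\log\log n)}$. The same bounds hold for monotone circuits
that decide the winner of a parity game with $n$ positions from the outcomes
assigned to its terminal positions.
\end{theorem}

Evaluating nested fixpoints amounts to solving parity games \cite{ej91,ma97}.
The quasi-polynomial methods of \cite{cjkls17,jl17}, and their versions for
general fixpoints \cite{hs21,anp21}, give monotone circuits of size
$n^{O(\log n)}$. Quasi-polynomial lower bounds are known for restricted
methods that must contain a universal tree \cite{cdfjlp19,anp21}. To our
knowledge, no superpolynomial bound was known for unrestricted monotone
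circuits. Theorem~\ref{main} shows that a quasi-polynomial barrier holds for
all of them, and also that universal trees do not give the right exponent.
Polynomial time bounds for parity games have recently been reported
\cite{mpg26}. By Theorem~\ref{main}, no such algorithm can be carried out by
polynomial-size monotone circuits.

The connection between 3-valued propagation and monotone circuits is known
\cite{bknw09,ikllms19}. It shows that some polynomial-time properties, such as
the existence of a matching, are hard to propagate. Here the hard property is
built from conjunction, disjunction and fixpoints alone.

The lower bound has two parts. We attach to each edge of a tree a comparison
between two numbers. The comparisons order the nodes, and the ranks of a
nested definition can enforce this order without storing the numbers. The
first part shows that describing the order by a list of combinatorial
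rectangles requires a very long list. The second part extracts such a list
from any monotone circuit, using the lifting method of Garg, G\"o\"os, Kamath
and Sokolov \cite{ggks18}. The upper bound comes from a local search in which
two parties guess, and gradually correct, the relative order of a few ranks.

\section{Modal theories and nested definitions --- preliminaries}

We recall the operator of \cite{dmt98}. A {\em belief pair} is a pair $(P,S)$
of sets of 2-valued interpretations with $S\subseteq P$. Formulas are
evaluated at an interpretation by Kleene's tables. A modal atom $KF$ is $\Tr$
if $F$ is $\Tr$ throughout $P$, is $\Fa$ if $F$ is $\Fa$ somewhere in $S$, and
is $\Un$ otherwise. The operator $\DER{T}$ maps $(P,S)$ to $(P',S')$, where
$P'$ consists of the interpretations at which no formula of $T$ is $\Fa$, and
$S'$ of those at which all are $\Tr$. Its least fixpoint is reached by
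iteration from the pair in which $P$ is everything and $S$ is empty.

A {\em Horn modal theory} is a finite set of implications
\[
b_1\wedge\dots\wedge b_i\wedge Kc_1\wedge\dots\wedge Kc_j\wedge
\neg Kd_1\wedge\dots\wedge\neg Kd_l\supset a,
\]
where all the letters are atoms. Both translations of logic programs in
\cite{dmt98} have this form. The size of a theory is its number of atom
occurrences. A {\em monotone circuit} has binary $\wedge$ and $\vee$ gates,
inputs and constants; all of these count as gates. We write
$[m]=\{1,\dots,m\}$. The {\em density} of a subset of a finite product is its
uniform measure.

A {\em nested definition} $\Delta$ has {\em parameters} and {\em defined
atoms}, one of which is the {\em goal} $g$. Each defined atom has a positive
integer {\em rank} and one equation, whose right side is a nonempty
conjunction or disjunction of atoms. Equations of odd rank are solved by least
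fixpoints and equations of even rank by greatest fixpoints. Smaller ranks are
further outside. For a set $Z$ of true parameters, $f_\Delta(Z)\in\{0,1\}$ is
the resulting value of $g$. The function $f_\Delta$ is monotone.

We use only the standard game description of $f_\Delta$ \cite{ej91,ma97}. A
play starts at $g$. Player Even chooses disjuncts and player Odd chooses
conjuncts. Even wins a play that ends in a parameter from $Z$, and an infinite
play in which the least rank seen infinitely often is even. Odd wins the other
plays. Then $f_\Delta(Z)=1$ if and only if Even has a winning strategy.

\begin{example}{\rm
Take the equations $p=q\vee a$ and $q=p$, with goal $p$ and parameter $a$. If
$p$ has rank 1 and $q$ has rank 2, the goal is equivalent to $a$. If $p$ has
rank 3 and $q$ has rank 2, the goal is always true.}
\end{example}

For a 3-valued assignment $I$ to the parameters, let $\Delta(I)$ be $\Tr$ if
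$f_\Delta$ is 1 on all completions of $I$, $\Fa$ if it is 0 on all of them,
and $\Un$ otherwise. Let $C_I$ consist of the fact $a$ for each true parameter
$a$, and of $\neg Ka\supset a$ for each unknown one.

\begin{definition}\label{flat}
A {\em flattening} of $\Delta$ is a Horn modal theory $T$, with no parameter
as the head of an implication, such that for every $I$ the value of $Kg$ in
the least fixpoint of $\DER{T\cup C_I}$ is $\Delta(I)$.
\end{definition}

\begin{proposition}\label{circ}
(1) A monotone circuit of size $s$ for $f_\Delta$ yields a flattening of size
$O(s)$.\\
(2) A flattening of size $s$ yields a monotone circuit of size $O(s^3)$ for
$f_\Delta$. For this it suffices that, whenever $I$ has no false parameters,
$Kg$ gets the value $\Tr$ exactly if $\Delta(I)=\Tr$.
\end{proposition}

\begin{proof}
Let $L_i$ be the set of atoms $p$ for which $Kp$ is $\Tr$ after $i$ steps, and
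$U_i$ the set of those for which it is not $\Fa$. Thus $L_0$ is empty and
$U_0$ contains all atoms. Let $\Gamma(A,B)$ be the least model of the definite
theory obtained by reading $Kc$ as ``$c\in A$'' and $\neg Kd$ as
``$d\notin B$''. The definition of the derivation operator gives
\[
L_{i+1}=\Gamma(L_i,U_i),\qquad U_{i+1}=\Gamma(U_i,L_i).
\]

(1) Write each gate as definite clauses, with $g$ for the output. Then $L_1$
and $U_1$ evaluate the circuit on the least and the greatest completion of
$I$, and the iteration is stationary from there on.

(2) Let the parameters in $Z$ be true and the others unknown. Every parameter
is in every $U_i$, and for $i\geq1$ the parameters in $L_i$ are those in $Z$.
We may therefore treat these memberships as constants and inputs. A least
model is computed by $s$ rounds of $O(s)$ monotone gates. Hence $L_{i+1}$ has
a monotone circuit of size $O(s^2)$ in $Z$, $L_i$ and the complement of $U_i$.
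By De Morgan's laws, so does the complement of $U_{i+1}$. The sets $L_i$ grow
and the sets $U_i$ shrink, so $O(s)$ steps suffice. The output is the
membership of $g$ in the last $L_i$.
\end{proof}

It remains to prove Theorem~\ref{main} for monotone circuits.

\section{A lower bound for flattening}

\subsection*{Orders on a tree}

Consider the complete $q$-ary tree of height $h$. A {\em labeling} assigns a
number from $[m]$ to each node other than the root. Given two labelings $x$
and $y$, call a node $c$ {\em high} if $x_c>y_c$ and {\em low} otherwise.

Let $u\neq v$ be nodes and let $w$ be their deepest common ancestor. If
$u\neq w$, we say that the pair $(u,v)$ {\em leaves} the child of $w$ whose
subtree contains $u$. If $v\neq w$, it {\em enters} the child of $w$ whose
subtree contains $v$. Put $u\prec_{x,y}v$ if the child that is left, if any,
is low and the child that is entered, if any, is high. Thus every node lies
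above the subtrees of its low children and below the subtrees of its high
children. Induction on $h$ shows that $\prec_{x,y}$ is a strict partial order.
We omit the subscript when it is clear.

\begin{definition}
Let $X$ and $Y$ be sets of labelings. A {\em ranking} on $X\times Y$ is a list
of rectangles $X_\ell\times Y_\ell$, $\ell\in[N]$, each marked with a node,
such that for all $(x,y)\in X\times Y$:\\
(1) for every node $v$, some rectangle marked $v$ contains $(x,y)$; we write
$\rho_v(x,y)$ for the index of the last one;\\
(2) $u\prec_{x,y}v$ implies $\rho_u(x,y)<\rho_v(x,y)$.
\end{definition}

Rankings resemble the rectangle overlays of \cite{pss14}. The pruning that
opens the next proof is a familiar device in that setting \cite{iw10,pss14}.

\begin{lemma}\label{rank}
Let $m\geq4$, and let $X$ and $Y$ have density at least $1/2$. If a ranking on
$X\times Y$ has length $N$ and $q>32\ln(4N)$, then $N\geq(m/2)^h$.
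\end{lemma}

\begin{proof}
We use induction on $h$. The case $h=0$ is trivial. Let $h>0$ and let $o$ be
the root.

As long as some $X\cap X_\ell$ is nonempty and has density below $1/(4N)$,
delete it from $X$. Each index is used at most once, so $X$ stays nonempty. Do
the same with $Y$. Let $\ell$ be the last index marked $o$ for which
$X'=X\cap X_\ell$ and $Y'=Y\cap Y_\ell$ are both nonempty. Both sets have
density at least $1/(4N)$, and
\begin{equation}\label{last}
\rho_o\leq\ell\ \text{ on } X\times Y,\qquad
\rho_o=\ell\ \text{ on } X'\times Y'.
\end{equation}

The coordinates form $q$ blocks, one for each child $c$ of $o$, consisting of
$c$ and its descendants. The density of a set is at most the product of the
densities of its projections to the blocks. So at most $16\ln(4N)<q/2$
projections of $X'$ have density below $15/16$, and likewise for $Y'$. Fix a
child $c$ for which both projections have density at least $15/16$.

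Call $i\in[m-1]$ {\em rich} if both sets
\[
\{x\in X'\colon x_c=i+1\},\qquad \{y\in Y'\colon y_c=i\}
\]
have projections of density at least $1/2$ to the proper descendants of $c$.
Each of the two conditions fails for at most $m/8$ values. Hence at least
$m-1-m/4\geq m/2$ values are rich.

Let $i$ be rich. Choose a preimage in the displayed set for each point of each
of the two projections. Let $R_i$ be the set of indices $\rho_v(x,y)$, where
$x$ and $y$ are chosen preimages and $v$ lies in the subtree of $c$. The
rectangles with these indices, restricted to the chosen preimages, form a
ranking for that subtree. By induction, $|R_i|\geq(m/2)^{h-1}$. The node $c$
is high for all these pairs. By (\ref{last}), every index in $R_i$ exceeds
$\ell$.

Suppose that $\ell'\in R_i\cap R_j$ for rich values $i<j$, and let $v$ be the
mark of $\ell'$. Then $X\cap X_{\ell'}$ contains some $x$ with $x_c=i+1$, and
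$Y\cap Y_{\ell'}$ contains some $y$ with $y_c=j$. For this pair $c$ is low, so
$v\prec_{x,y}o$ and
\[
\rho_o(x,y)>\rho_v(x,y)\geq\ell'>\ell .
\]
This contradicts (\ref{last}). So the sets $R_i$ are disjoint, and
$N\geq(m/2)^h$.
\end{proof}

\subsection*{The hard definitions}

From now on $h$ is large, $q=h^3$ and $m=h^h$. Place $m$ distinct {\em tokens}
at each node. Let $E$ consist of these tokens and one further token $*$. We
order tokens by their nodes, and put $*$ below all other tokens. Tokens at the
same node are incomparable. Let
\[
r=|E|,\qquad \kappa=r^4,\qquad M=\kappa^2 .
\]

A {\em move} is a tuple $\mu=(e,a,e',a',i,j)$ with $e\in E$,
$e'\in E\setminus\{*\}$, $a,a'\in[M]$ and $i,j\in[m]$. It leaves and enters
the same children as the pair of nodes of $e$ and $e'$. If $e=*$ or the two
nodes coincide, it leaves and enters nothing. If it leaves $c$ or enters $c'$,
it {\em emits}, respectively, the number
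\[
(2m+2)\dep(c)+2i+1 \qquad\text{or}\qquad (2m+2)\dep(c')+2j .
\]
Thus a move emits at most two numbers. All of them are below the even number
$\nu=(2m+2)(h+1)$.

The definition $\Delta_h$ has parameters $s_a$ and $t_\mu$, and equations
\begin{align*}
g&=\bigvee_a G_a, & G_a&=s_a\wedge A_{*,a},\\
A_{e,a}&=\bigwedge_{e'\neq *}B_{e,a,e'}, &
B_{e,a,e'}&=\bigvee_{a',i,j}C_{(e,a,e',a',i,j)},\\
C_\mu&=t_\mu\wedge A_{e',a'} &&\text{for }\mu=(e,a,e',a',i,j).
\end{align*}
The rank of $C_\mu$ is the least number emitted by $\mu$, if there is one. All
other ranks are $\nu$. The number $n_h$ of atoms is $\Theta(r^2M^2m^2)$, so
$\log n_h=\Theta(h\log h)$.

We test circuits on two families of inputs. Let
$\Sigma=(E\setminus\{*\})\cup\{\nil\}$, so that $|\Sigma|=r$. An {\em
addressing} is a function $\alpha\colon E\to[M]$, and a {\em table} is a
function $\beta\colon E\times[M]\to\Sigma$. Together they determine the
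function $\beta[\alpha]\colon e\mapsto\beta(e,\alpha(e))$.

For a labeling $x$ and an addressing $\alpha$, the input $Z^+(x,\alpha)$ makes
exactly the following parameters true:
\begin{itemize}
\item $s_{\alpha(*)}$;
\item each $t_\mu$ with $a=\alpha(e)$ and $a'=\alpha(e')$ such that $i=x_c$ if
$\mu$ leaves $c$, and $j=x_{c'}$ if $\mu$ enters $c'$.
\end{itemize}
Call $\mu$ {\em legal for} $y$ if either $e=*$, or the nodes of $e$ and $e'$
differ, $i\leq y_c$ if $\mu$ leaves $c$, and $j>y_{c'}$ if $\mu$ enters $c'$.
The input $Z^-(y,\beta)$ makes exactly the following parameters false:
\begin{itemize}
\item each $s_a$ with $\beta(*,a)=\nil$;
\item each $t_\mu$ with $\beta(e,a)=e'$ such that $\beta(e',a')=\nil$ or $\mu$
is not legal for $y$.
\end{itemize}

\begin{lemma}\label{tests}
The function $f_{\Delta_h}$ is $1$ on every $Z^+(x,\alpha)$ and $0$ on every
$Z^-(y,\beta)$.
\end{lemma}

\begin{proof}
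An infinite play determines a sequence of moves, and so a walk on the nodes.
Suppose that at least two nodes recur infinitely often, and let $w$ be the
deepest common ancestor of the recurring nodes. Some child of $w$ is left or
entered infinitely often. A child is left infinitely often if and only if it
is entered infinitely often. The least recurring rank is emitted on leaving or
entering a child of $w$, since all other recurring emissions belong to deeper
nodes.

On $Z^+(x,\alpha)$, Even always chooses the addresses given by $\alpha$ and
the numbers given by $x$. Every parameter that can be reached is true. If only
one node recurs in an infinite play, the only recurring rank is $\nu$.
Otherwise, entering a child $c$ emits an even number, and leaving it emits the
next larger number. So the least recurring rank is even.

On $Z^-(y,\beta)$, Odd moves to a false parameter whenever he can. As a
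result, the play reaches $A_{e,a}$ only if $\beta(e,a)\neq\nil$, and there he
chooses $e'=\beta(e,a)$. He never moves to a true parameter. In an infinite
play all moves are legal, so at least two nodes recur. If $c$ is left with the
number $i$ and entered with the number $j$, then $i\leq y_c<j$, and so
$2i+1<2j$. Hence the least recurring rank is odd.
\end{proof}

\subsection*{From circuits to rankings}

Let $\pi$ be a partial addressing. A nonempty set of addressings is {\em
spread with core} $\pi$ if all its members extend $\pi$ and, for every partial
addressing $\tau$ whose domain is disjoint from that of $\pi$, at most a
fraction $\kappa^{-|\tau|}$ of them extend $\tau$. The next lemma is the full
range lemma of Lovett, Meka, Mertz, Pitassi and Zhang \cite{lmmpz22}, for a
larger alphabet and with weaker parameters. We include a proof.

\begin{lemma}\label{range}
Let $\mathcal A$ be spread with core $\pi$. Let $\zeta$ map the domain of
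$\pi$ to $\Sigma$. Let $\mathcal B$ be a set of tables of density above
$\exp(-r^2/4)$, all satisfying $\beta(e,\pi(e))=\zeta(e)$ on that domain. Then
for some $\alpha\in\mathcal A$, every $z\colon E\to\Sigma$ extending $\zeta$
equals $\beta[\alpha]$ for some $\beta\in\mathcal B$.
\end{lemma}

\begin{proof}
Let $F$ be the complement of the domain of $\pi$. We may assume
$F\neq\emptyset$. Suppose that each $\alpha\in\mathcal A$ misses some
$z^\alpha$. Then no table in $\mathcal B$ satisfies any of the conditions
\[
\beta(e,\alpha(e))=z^\alpha(e)\text{ for all }e\in F
\qquad(\alpha\in\mathcal A).
\]
We bound the probability that a uniform table satisfies none of them.

Take one cell of the table and replace all symbols required at that cell by
$\nil$. This does not increase the probability that some condition holds.
Indeed, fix the other cells. The conditional probability is either $0$ both
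before and after, or $1$ both before and after, or at least $1/r$ before and
exactly $1/r$ after. So we may assume that all required symbols are $\nil$.

Janson's inequality \cite[Chapter 2]{jlr00} now bounds the probability that no
condition holds by $\exp(-\lambda^2/(2\Lambda))$. Here $\lambda$ is the
expected number of conditions that hold. The quantity $\Lambda$ is the sum,
over ordered pairs of conditions that share a cell (equal pairs included), of
the probability that both hold. Two independent uniform members of
$\mathcal A$ agree on $J\subseteq F$ with probability at most $\kappa^{-|J|}$.
Therefore
\[
\Lambda/\lambda^2\leq\sum_{\emptyset\neq J\subseteq F}(r/\kappa)^{|J|}
\leq(1+r^{-3})^r-1\leq2r^{-2}.
\]
So $\mathcal B$ has density at most $\exp(-r^2/4)$, a contradiction.
\end{proof}

\begin{lemma}\label{lift}
If $f_{\Delta_h}$ has a monotone circuit of size $s\leq2^{h^3}$, then there is
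a ranking of length at most $r(4s)^5$ on the set of all pairs of labelings.
\end{lemma}

\begin{proof}
Number the gates $1,\dots,s$ so that the output is first and each gate
precedes its arguments. Let $k=\lfloor\log_\kappa4s\rfloor$. Since $h$ is
large, $3k<m$ and $(4s)^{-4}>\exp(-r^2/4)$. A {\em record} is a pair
$(\pi,\zeta)$ of partial functions from $E$ to $[M]$ and to $\Sigma$, with a
common domain of size at most $k$. There are at most
$(1+r^2M)^k\leq\kappa^{3k}\leq(4s)^3$ records.

\medskip\noindent{\em Decomposing the gates.}
This step follows \cite{ggks18}. The point to note is that the first procedure
below depends only on $x$ and the second only on $y$.

Fix $x$ and process the gates $\gamma=s,\dots,1$. Take the addressings
$\alpha$, not yet discarded, for which $\gamma$ is $1$ on $Z^+(x,\alpha)$.
While this set has density at least $1/(4s)$, choose a maximal $\pi$ that is
extended by at least a fraction $\kappa^{-|\pi|}$ of its members, and split
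those members off as a {\em piece} at $\gamma$. Discard the final remainder.
By maximality, each piece is spread with core $\pi$. Its density lies between
$\kappa^{-|\pi|}/(4s)$ and $M^{-|\pi|}$, so $|\pi|\leq k$.

Fix $y$ and process the gates in the same order. Take the tables $\beta$, not
yet discarded, for which $\gamma$ is $0$ on $Z^-(y,\beta)$. The {\em fiber} of
a record $(\pi,\zeta)$ at $\gamma$ consists of those among them with
$\beta(e,\pi(e))=\zeta(e)$ on the domain of the record. A fiber is {\em large}
if its density is at least $(4s)^{-4}$. After forming all fibers at $\gamma$,
discard the members of those that are not large. Discarding affects only the
gates processed afterwards.

Each procedure discards a set of density at most $1/4$ in total. Call
$(\gamma,\pi,\zeta)$ {\em feasible for} $(x,y)$ if $\pi$ is the core of a
piece at $\gamma$ and the fiber of $(\pi,\zeta)$ at $\gamma$ is large. The
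pairs for which a given triple is feasible form a rectangle. We add a gate $0$
whose only argument is the output. Its only piece consists of the addressings
never discarded, and its only fiber of the tables never discarded. Both have
density at least $3/4$, so the piece is spread with empty core and the fiber
is large. Thus $(0,\emptyset,\emptyset)$ is always feasible.

\medskip\noindent{\em Advancing along the order.}
Fix $(x,y)$. A token is {\em active} in $\zeta$ if it is $*$ or a value of
$\zeta$. For a node $v$, call $\zeta$ {\em $v$-sound} if
\begin{itemize}
\item it maps no active token to $\nil$; and
\item whenever $\zeta(e)=e'\neq\nil$, we have $e\prec e'$, and the node of
$e'$ equals $v$ or is $\prec v$.
\end{itemize}
Let $\varphi_v$ be the largest $\gamma$ that has a feasible triple
$(\gamma,\pi,\zeta)$ with $\zeta$ $v$-sound. Gate $0$ shows that it exists. We
claim that
\begin{equation}\label{adv}
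v\prec v'\quad\text{implies}\quad\varphi_v<\varphi_{v'} .
\end{equation}

Take such a triple with $\gamma=\varphi_v$. Apply Lemma~\ref{range} to its
piece and fiber, obtaining $\alpha$. For each total $z$ extending $\zeta$, fix
$\beta_z$ in the fiber with $\beta_z[\alpha]=z$. The gate $\gamma$ is $1$ on
$Z^+(x,\alpha)$ and $0$ on every $Z^-(y,\beta_z)$. In particular, it is not a
constant.

Nor is it an input. If it were $s_a$, every $z$ would have $z(*)=\nil$. Then
$\zeta(*)=\nil$, contrary to soundness. If it were $t_\mu$, with tokens $e$
and $e'$, then every $z$ would satisfy
\[
z(e)=e'\qquad\text{and}\qquad\bigl(z(e')=\nil\ \text{ or }\ e\not\prec e'\bigr).
\]
Here we use that the numbers in $\mu$ agree with $x$, so that $\mu$ is legal
for $y$ exactly when $e\prec e'$. The first condition forces $\zeta(e)=e'$,
and soundness gives $e\prec e'$. The second then forces $\zeta(e')=\nil$,
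although $e'$ is active.

So $\gamma$ has arguments. The addressing $\alpha$ was not discarded at any
gate numbered above $\gamma$. Hence it lies in a piece at each argument that
is $1$ on $Z^+(x,\alpha)$. Let $J$ be the union of the domains of the cores of
these pieces, so $|J|\leq2k$. Since $3k<m$, there is a token $\hat e$ at $v'$
outside both $J$ and the domain of $\zeta$. Extend $\zeta$ to $z$ by mapping
every unassigned active token to $\hat e$, and every other unassigned token to
$\nil$.

Some argument $\gamma'$ of $\gamma$ is $1$ on $Z^+(x,\alpha)$ and $0$ on
$Z^-(y,\beta_z)$. Let $\pi'$ be the core of the piece containing $\alpha$ at
$\gamma'$, and let $\zeta'$ be the restriction of $z$ to the domain of $\pi'$.
The table $\beta_z$ was not discarded at any gate numbered above $\gamma$. So
it lies in the fiber of $(\pi',\zeta')$ at $\gamma'$, and that fiber is large.
Thus $(\gamma',\pi',\zeta')$ is feasible.

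Finally, $\zeta'$ is $v'$-sound. A token active in $\zeta'$ is either active
in $\zeta$, and then not mapped to $\nil$ by $z$, or is $\hat e$, which lies
outside the domain of $\zeta'$. Every token active in $\zeta$ is $\prec\hat e$,
by $v\prec v'$ and transitivity. This gives the second condition of soundness.
As $\gamma'>\gamma$, (\ref{adv}) follows.

\medskip\noindent{\em Forming the list.}
Whether $\zeta$ is $v$-sound depends on at most $2k$ instances of $\prec$.
These depend on the comparisons at no more than $4k$ nodes, which are
determined by $\zeta$ and $v$. Once the values of $x$ at these nodes are
fixed, soundness is a condition on $y$ alone. So the pairs for which
$(\gamma,\pi,\zeta)$ is feasible and $\zeta$ is $v$-sound form a union of at
most $m^{4k}\leq\kappa^k\leq4s$ rectangles. Mark them with $v$.

List the rectangles for all triples and all nodes in nondecreasing order of
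$\gamma$. The last rectangle marked $v$ that contains $(x,y)$ belongs to the
gate $\varphi_v$. By (\ref{adv}), the list is a ranking. Its length is at most
$(s+1)(4s)^3\cdot r\cdot4s\leq r(4s)^5$.
\end{proof}

\begin{theorem}\label{lower}
Every monotone circuit for $f_{\Delta_h}$ has size $2^{\Omega(h^2\log h)}$,
that is, $n_h^{\Omega(\log n_h/\log\log n_h)}$.
\end{theorem}

\begin{proof}
We may assume that the size $s$ is at most $2^{h^3}$. Lemma~\ref{lift} gives a
ranking of length $N\leq r(4s)^5$. If $N<(m/2)^h$, then
$32\ln(4N)=O(h^2\log h)<h^3=q$, which contradicts Lemma~\ref{rank}. Hence
$r(4s)^5\geq(h^h/2)^h$, while $\log r=O(h\log h)$. The second form follows
from $\log n_h=\Theta(h\log h)$.
\end{proof}

For a given $n$, take the largest $h$ with $n_h\leq n$. Since
$\log n_{h+1}=O(\log n_h)$, Theorem~\ref{lower} and Proposition~\ref{circ}
give the lower bounds in Theorem~\ref{main}.

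\section{A matching upper bound}

Let $\Delta$ have $n$ atoms, with $n$ large, and assume that $f=f_\Delta$ is
not constant. After renumbering, the ranks lie in $[d]$ with $d\leq n+1$. We
give Alice a set $Z^+$ with $f(Z^+)=1$ and Bob a set $Z^-$ with $f(Z^-)=0$.
They look for a parameter in $Z^+\setminus Z^-$. We use the following known
passage from local search to circuits \cite{ra95,so17}.

\begin{lemma}\label{pls}
Suppose that there are $Q$ partially ordered states, each with a rectangle of
input pairs. Suppose that a deterministic protocol of $b$ bits finds, for any
pair, a state containing it. Suppose that on the rectangle of each state a
deterministic protocol of $b$ bits finds either a parameter in
$Z^+\setminus Z^-$ or a smaller state containing the pair. Then $f$ has a
monotone circuit of size $O(Q2^b)$.
\end{lemma}

\begin{proof}
Proceed upwards in the order of states, and from the leaves to the root in
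each protocol. For each protocol node that is reached by some pair, build a
gate that is $1$ on Alice's side of its rectangle and $0$ on Bob's side. At a
leaf use the parameter, or the gate already built for the state found. Use
$\vee$ where Alice speaks and $\wedge$ where Bob speaks. Treat the initial
protocol last.
\end{proof}

We also use signatures, or progress measures \cite{ej91,ju00}. Alice has a set
$W^+$ of atoms containing $g$, whose parameters all lie in $Z^+$, and a map
$\xi\colon W^+\to\mathbb N^d$ that vanishes at even coordinates. If a defined
atom $p$ is in $W^+$, then each conjunct, or some disjunct, $p'$ of its
equation is in $W^+$ and satisfies $\xi(p')\leq\xi(p)$ lexicographically on
the coordinates up to the rank of $p$. The inequality is strict if that rank
is odd. Bob has the dual objects: a set $W^-$ containing $g$ and no parameter
of $Z^-$, and a map $\eta$ on $W^-$, with the roles of the two parities and of
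the two connectives exchanged.

On $W^+\cap W^-$ put $\theta=\xi+\eta$. A parameter in this set solves the
search problem. For a defined atom $p$ in it, Alice can name a disjunct, or
Bob a conjunct, $p'\in W^+\cap W^-$ such that $\theta(p')<\theta(p)$
lexicographically. We must make this decrease visible with few states.

\begin{theorem}\label{upper}
The function $f_\Delta$ has a monotone circuit of size
$n^{O(\log n/\log\log n)}$.
\end{theorem}

\begin{proof}
Let $k=\lceil\sqrt{\log n}\,\rceil$. We describe an atom $p\in W^+\cap W^-$ in
phases. In each phase Alice has a set $A\subseteq W^+$ and Bob a set
$B\subseteq W^-$, both containing $p$. Initially $A=W^+$ and $B=W^-$.

\medskip\noindent{\em One phase.}
Alice forms the tree of prefixes of the vectors $\xi(p')$, $p'\in A$. Its
level $t$ consists of the prefixes of length $t$. A node is {\em heavy} if the
vectors of more than $|A|/k$ atoms extend it, and {\em light} otherwise. A
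level is {\em special} if it contains two heavy siblings. The heavy nodes form
a tree with fewer than $k$ leaves, so fewer than $k$ levels are special. All
of them are odd.

She gives the children of each heavy node {\em values} that increase with
their last coordinate. Heavy children get $0,1,2,\dots$. Light children get
non-integers in $(-1,k)$ with denominator $n+1$. At a level that is not
special, every heavy node has the value $0$. Bob does the same with $\eta$ and
$B$. His special levels are even.

The {\em exit level} $t$ of $p$ is the first level at which one of its two
paths is light. If there is none, put $t=d+1$. If $t\leq d$, the light node is
Alice's for odd $t$ and Bob's for even $t$. The {\em descriptor} of $p$
consists of:
\begin{itemize}
\item the number $t$;
\item for each party, the list of values on the path of $p$ at that party's
special levels before $t$;
\item if $t\leq d$, the value $\lambda$ of the light node, and a bit telling
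whether $t$ is special.
\end{itemize}
There are $n^{O(1)}k^{O(k)}=n^{O(1)}$ descriptors. The parties can compute the
descriptor of $p$ with $O(\log n)$ bits. The statement that $p$ has a given
descriptor is a conjunction of a condition on Alice's input and one on Bob's.

From the descriptor, each party can recover its own prefix for $p$ of length
$\min(t,d)$. If $t=d+1$, the description ends, and it determines $\theta(p)$
for the given inputs. Otherwise the next phase uses those atoms of $A$ and of
$B$ that share the respective prefix. The product $|A||B|$ drops by a factor
of at least $k$. So there are at most
$1+2\log_kn=O(\log n/\log\log n)$ phases.

\medskip\noindent{\em Headers.}
An {\em interleaving} numbers the special levels of both parties together by
$1,2,\dots$, preserving each party's own order. It is specified by a string of
fewer than $2k$ bits, without naming the levels. A {\em header} consists of an
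interleaving and, for each party, the sum over its special levels of the level
times its number. The {\em score} of a header is the total of the two sums.
There are $n^{O(1)}$ headers, and each party can check its own part of one.
All special levels are distinct. By the rearrangement inequality, the {\em
true} interleaving, which lists them in increasing order, is the only one of
maximum score.

A descriptor and an interleaving determine a {\em word} of rational numbers.
Merge the two lists of the descriptor as the interleaving prescribes, and
append one letter:
\[
\begin{cases}
\lambda&\text{if $t$ is special},\\
\lambda+2k(d+1-t)\,\mathrm{sgn}\,\lambda&\text{if $t\leq d$ is not special},\\
0&\text{if }t=d+1.
\end{cases}
\]

Suppose that $p,p'\in A\cap B$ have different descriptors and
$\theta(p')<\theta(p)$. We claim that, under the true interleaving, the word
of $p'$ is lexicographically smaller than that of $p$. Let $\tau$ be the first
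level at which the two vectors differ. It is at most both exit levels, since
otherwise the descriptors would be equal. The words agree in the letters for
the special levels before $\tau$. At level $\tau$, the value for $p'$ is
smaller than the value for $p$.

If $\tau$ is special, these two values are the next letters. If it is not, at
least one of the atoms exits at $\tau$. If both do, the appended letters are
ordered like the values. If only one does, the other has the value $0$ at
$\tau$, and its next letter has absolute value below $k+2k(d-\tau)$. The
letter of the exiting atom has the sign of its value and absolute value above
$2k(d+1-\tau)$. The claim holds in every case.

\medskip\noindent{\em States.}
A state consists of an atom $p$ and, for each phase of its description, a
header and a descriptor. Its rectangle consists of the input pairs for which
$p\in W^+\cap W^-$, the descriptors are those of $p$, and each header has the
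right numbers of levels and the right sums. The interleavings need not be
true. There are $n^{O(\log n/\log\log n)}$ states. Order them
lexicographically by the key
\[
(-\mathit{score}_1,\ \mathit{word}_1,\ -\mathit{score}_2,\ \mathit{word}_2,\ \dots).
\]

To start, the parties describe $g$. In every header they use the {\em default}
interleaving, which puts Alice's levels first. In a state whose atom is a
parameter they stop. In any other state, with atom $p$, they name $p'$ with
$\theta(p')<\theta(p)$ and compute its descriptors.

There is a first phase in which the descriptors of $p$ and $p'$ differ. Up to
and including that phase, both atoms have the same sets $A$ and $B$. The
parties keep the headers of the earlier phases. For that one phase they
exchange all special levels, using $O(k\log n)$ bits, and install the true
header. For the later phases they use default headers.

The new state contains the input pair. If the replaced interleaving was not
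true, the score of that phase has increased. If it was true, the score is
unchanged and the word has decreased. In both cases the new state is smaller.
Each step uses $O(\log^2n/\log\log n)$ bits, so Lemma~\ref{pls} gives the
result.
\end{proof}

Together with Proposition~\ref{circ}, this completes the proof of
Theorem~\ref{main}. The upper bound concerns size. We make no claim about the
time needed to construct the flattening.

\section{Relationship to Logic Programming}

For the two translations of \cite{dmt98}, the recurrences in the proof of
Proposition~\ref{circ} compute the well-founded model and Fitting's model. The
flattening obtained from a circuit is an acyclic definite program, and it is
correct under either translation. Theorem~\ref{main} therefore holds for
normal logic programs under either semantics, with the rule
$a\leftarrow\n(a)$ marking an unknown parameter.

The lower bound also limits the use of the least fixpoint for pruning, one of
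the applications proposed in \cite{dmt98}. Say that a program $P$, with no
parameter in a head, {\em encodes} $\Delta$ if for each set $Z$ of parameters
$P\cup Z$ has a stable model, and each of its stable models contains $g$
exactly when $f_\Delta(Z)=1$. Let $P_Z$ extend $P\cup Z$ by a free choice
$a\leftarrow\n(a')$, $a'\leftarrow\n(a)$ for each parameter $a\notin Z$, where
$a'$ is a new atom.

\begin{corollary}
Let $P$ encode $\Delta_h$. Suppose that, for every $Z$, the well-founded model
of $P_Z$ makes $g$ true whenever all stable models of $P_Z$ do. Then $P$ has
size $n_h^{\Omega(\log n_h/\log\log n_h)}$.
\end{corollary}

\begin{proof}
By monotonicity, all stable models of $P_Z$ contain $g$ if and only if
$f_{\Delta_h}(Z)=1$. The well-founded model is sound for stable models, so by
the hypothesis it makes $g$ true in exactly these cases. A free choice leaves
its parameter unknown at every step of the iteration. Hence the proof of
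Proposition~\ref{circ}(2) applies.
\end{proof}

Keeping a fixed number of levels does not help either, even if all parameters
are 2-valued. A nested definition with $s$ atoms and $D$ distinct ranks unrolls
into a monotone circuit of size $s^{O(D)}$. This gives the following.

\begin{corollary}
Every nested definition with $D$ distinct ranks that computes $f_{\Delta_h}$
has $n_h^{\Omega(\log n_h/(D\log\log n_h))}$ atoms.
\end{corollary}

Finally, the restriction to Horn modal theories in Definition~\ref{flat} is
necessary. Bob's signatures can be chosen with entries at most $n$
\cite{ju00}. So there is a formula $V$ of polynomial size, over new objective
atoms, which says that these atoms describe a set $W^-$ containing $g$ and a
map $\eta$ that meet Bob's conditions at all defined atoms. Let $w_a$ express
$a\in W^-$, and put
\[
\Cert=V\wedge\bigwedge_a(w_a\supset\neg Ka),
\]
where $a$ ranges over the parameters. Take the theory with the single formula
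$K(\neg\Cert)\supset g$, and add $C_I$. After one step each $Ka$ has the value
$I(a)$, and the new atoms are unconstrained. Then $K(\neg\Cert)$ is $\Tr$
exactly if every such $W^-$ contains a true parameter. It is $\Fa$ exactly if
some such $W^-$ contains only false parameters. Hence it has the value
$\Delta(I)$, and so does $Kg$ in the least fixpoint.

Thus the full semantics of \cite{dmt98} expresses every nested definition in
polynomial size, while its logic programming fragment needs size
$n^{\Theta(\log n/\log\log n)}$ in the worst case.

\end{document}
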